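\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bff}{{\bf f}}
\newcommand{\bz}{{\boldsymbol\zeta}}
\newcommand{\bph}{{\boldsymbol\phi}}
\newcommand{\bvp}{{\boldsymbol\varphi}}
\newcommand{\bps}{{\boldsymbol\psi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Stress concentration in random suspensions]{Limit Laws for the Stress Concentration in Random Suspensions of Rigid Particles in Stokes Flow}
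\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the size and the limit distribution of the largest stress in a Stokes flow containing $N$ randomly placed rigid discs or balls. The particles follow a hard-sphere Gibbs distribution of arbitrary activity, and no diluteness, separation or mixing is assumed. In dimension two the maxima of the velocity gradient and of the Cauchy stress are of exact orders $N^{1/2}$ and $N$. In dimension three they are of exact orders $N/\log N$ and $N^{3/2}/\log N$. After normalization they converge in law, and the limits are given by Weibull's weakest-link formula, evaluated on the homogenized flow. The Weibull moduli are $2$ and $1$ in the plane, and $1$ and $2/3$ in space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Problem Formulation}
Damage in a composite starts where the stress is largest. For this reason Babu\v{s}ka, Andersson, Smith and Levin \cite{Bab} studied numerically the statistics of the stress among randomly placed fibers. Their work led to a detailed theory of the field between two neighboring inclusions. For finite contrast the gradient stays bounded as the inclusions approach each other \cite{LV,LN}. For rigid inclusions at distance $h$ in an elastic matrix, the blow-up rate is $h^{-1/2}$ in dimension two and $(h|\log h|)^{-1}$ in dimension three; see \cite{BLL,BLL2} and the surveys \cite{K,DY}. For Stokes flow, Ammari, Kang, Kim and Yu \cite{AKKY} found the asymptotics of the stress between two equal discs. Li and Xu \cite{LX} treated two convex particles in the plane. They obtained the bounds $Ch^{-1/2}$ for the gradient and $Ch^{-1}$ for the pressure, and a matching lower bound for the gradient when a certain blow-up factor does not vanish. For dimension three see \cite{LX2,HK}.

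These results concern two particles in a prescribed position. For a random suspension, the available theorems describe averages. Homogenization was proved for uniformly separated particles in \cite{DG1}, under moment bounds on the gaps in \cite{D}, and under bounds on the size of clusters in \cite{DG2}; see \cite{GG} for the scalar problem. In engineering, extremes are described by Weibull's postulate \cite{W}: a sample survives with probability $\exp(-\int\Phi\,\mathrm dx)$, where $\Phi$ is a homogeneous function of the macroscopic stress. The degree of $\Phi$, called the Weibull modulus, is fitted to experiments. Breakdown in random networks has also been studied by heuristic and numerical methods, for example in \cite{DLB}. To our knowledge, the order of magnitude and the law of the maximal stress have not been derived from the equations for a random suspension whose particles can come arbitrarily close. We do so here for the equilibrium hard-sphere model.

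Let $d\in\{2,3\}$. Let $X\subset\R^d$ be a stationary ergodic \emph{hard-sphere Gibbs process} with activity $z>0$. This means that the points of $X$ are at mutual distances larger than $2$, and that the Georgii--Nguyen--Zessin identity \cite{NZ}
\begin{equation}\label{GNZ}
\E\sum_{x\in X}F(x,X\setminus\{x\})=z\,\E\int_{\{\dist(x,X)>2\}}F(x,X)\,\mathrm dx
\end{equation}
holds for all measurable $F\geq0$. Such processes exist for every $z$, see \cite{Der}, and their volume fractions approach close packing as $z\to\infty$ \cite{MM}. We do not assume that $z$ is small or that the process is unique. We denote by $\lambda>0$ the mean number of points per unit volume.

Let $D\subset\R^d$ be a smooth bounded connected open set, and let $\bvp\in C_c^\infty(\R^d;\R^d)$ be divergence free. For large $L$ set
\[
X_L:=\{y\in X: B_3(y)\subset LD\},\qquad \Omega:=LD\setminus\bigcup_{y\in X_L}\overline{B_1(y)}.
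\]
The number $N$ of particles is asymptotic to $\lambda|D|L^d$. We take the viscosity equal to one and write $e(\bu)=\frac12(\nabla\bu+\nabla\bu^{\mathrm T})$ and $\sigma[\bu,p]=2e(\bu)-p\mathbb I$. Let $(\bu_L,p_L)$, with $\bu_L\in H^1(\R^d;\R^d)$ and $\int_\Omega p_L=0$, be the solution to
\begin{equation}\label{sto}
\begin{cases}
\Delta\bu=\nabla p,\quad \nabla\cdot\bu=0,&\text{in }\Omega,\\
e(\bu)=0,&\text{in }B_1(y),\ y\in X_L,\\
\int_{\partial B_1(y)}\bps\cdot\sigma[\bu,p]\nu=0,&y\in X_L,\ \bps\text{ any rigid motion},\\
\bu=L\bvp(\cdot/L),&\text{outside }LD.
\end{cases}
\end{equation}
Here $\nu$ is the outer normal of the particle. A dilation, which does not change $\nabla\bu$ or $p$, turns \eqref{sto} into the problem of \cite{LX} in the fixed domain $D$, with boundary data $\bvp$ and with $N$ particles of radius $1/L$. The same equations describe an incompressible elastic matrix with rigid fibers or grains.

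We also recall the homogenized problem, as in \cite{DG2}. For a trace-free matrix $E$, consider the random divergence-free fields $\bu$ that are rigid on every $B_1(y)$, $y\in X$, and have a stationary square-integrable gradient with mean $E$. Let $\bu_E$ minimize $\E|e(\bu)|^2$ among them. The effective viscosity is the quadratic form $E:\mathbb BE=\E|e(\bu_E)|^2$ on the space $\mathbb M_0$ of trace-free symmetric matrices. The homogenized flow $\bar\bu$ minimizes $\int_De(\bu):\mathbb Be(\bu)$ among divergence-free fields equal to $\bvp$ on $\partial D$.

\subsection{Limit Laws of $|\nabla\bu|$ and $|\sigma|$}
Set $\eps:=L^{-d}$, which is the order of the smallest gap in the sample, and define
\[
\kappa(h):=\begin{cases}h^{1/2},&d=2,\\ |\log h|^{-1},&d=3,\end{cases}
\qquad g_1(h):=\frac{\kappa(h)}{h},\qquad g_2(h):=\frac{\kappa(h)}{h^{3/2}}.
\]
Then $g_j(\theta h)/g_j(h)\to\theta^{-1/m_j}$ as $h\to0$, where
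\[
m_1:=\frac2{d-1},\qquad m_2:=\frac2d.
\]
In $L^\infty$ norms, matrices are measured in the operator norm.

\begin{theorem}[Limit Laws]\label{thm1}
There are continuous functions $\Phi_1,\Phi_2:\mathbb M_0\to[0,\infty)$, depending only on the law of $X$ and satisfying $\Phi_j(tE)=|t|^{m_j}\Phi_j(E)$, with the following property. For all $D$ and $\bvp$ as above, every open set $U\subset D$ with $|\partial U|=0$, and every $t>0$,
\begin{align*}
{\rm(i)}\quad&\lim_{L\to\infty}\PP\Big(\|\nabla\bu_L\|_{L^\infty(\Omega\cap LU)}\leq t\,g_1(\eps)\Big)
=\exp\Big(-t^{-m_1}\int_U\Phi_1(e(\bar\bu))\,\mathrm dx\Big),\\
{\rm(ii)}\quad&\lim_{L\to\infty}\PP\Big(\|\sigma[\bu_L,p_L]\|_{L^\infty(\Omega\cap LU)}\leq t\,g_2(\eps)\Big)
=\exp\Big(-t^{-m_2}\int_U\Phi_2(e(\bar\bu))\,\mathrm dx\Big).
\end{align*}
\end{theorem}

\begin{remark}
Multiply the boundary data by a load $\tau/g_2(\eps)$. By (ii), the probability that the stress nowhere exceeds $1$ tends to $\exp(-\int_D\Phi_2(\tau e(\bar\bu)))$. This is Weibull's formula, with a modulus that does not depend on the concentration. The functions $\Phi_j$ are given in \eqref{Phi}, as moments of the torques on two touching particles inside the infinite suspension.
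\end{remark}

\begin{remark}
The theorem concerns equal spherical particles with the equilibrium distribution. We do not treat other shapes, or the distributions produced by a sustained shear, and we obtain no rate of convergence.
\end{remark}

\subsection{Lower Bounds of $|\nabla\bu|$ and $|\sigma|$}
Lower bounds for two particles usually require the hypothesis that a blow-up factor is nonzero. In the random problem no such hypothesis is needed.

\begin{theorem}[Lower Bounds]\label{thm2}
We have $\Phi_1(E)>0$ and $\Phi_2(E)>0$ for every $E\in\mathbb M_0\setminus\{0\}$. Consequently, unless $\bvp$ coincides on $\partial D$ with a rigid motion, the random variables
\begin{align*}
&N^{-1/2}\|\nabla\bu_L\|_{L^\infty(\Omega)},&&N^{-1}\|\sigma[\bu_L,p_L]\|_{L^\infty(\Omega)},&&\text{if }d=2,\\
&\frac{\log N}{N}\|\nabla\bu_L\|_{L^\infty(\Omega)},&&\frac{\log N}{N^{3/2}}\|\sigma[\bu_L,p_L]\|_{L^\infty(\Omega)},&&\text{if }d=3,
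\end{align*}
converge in law to nondegenerate Fr\'echet distributions on $(0,\infty)$.
\end{theorem}

\begin{remark}
For two equal discs in a linear flow, the stress is only of order $h^{-1/2}$ \cite{AKKY}. A model of isolated pairs would therefore predict the order $N^{1/2}$ for the stress in the plane, instead of $N$. The larger order is caused by the rolling of one particle on the other. Symmetry forbids this motion for an isolated pair, but a third particle excites it.
\end{remark}

\subsection{Main Difficulties and Strategy of the Proof}
The smallest gaps of a random sample are expected to be Poisson distributed, as in \cite{SB}, and the leading profiles in a gap are those of classical lubrication theory \cite{KK}. However, the amplitudes of these profiles depend on all the particles. This causes three difficulties.

First, the particles at a narrow gap may have other close neighbors. In the plane, large pressure differences can then drive fluid through the gap. We need estimates in terms of the local energy only, with an integrable dependence on the second smallest gap. We follow the method of auxiliary functions of \cite{LX}, include the flux through the gap as an unknown, and prove the remainder estimates in this local form.

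Second, the local energy is correlated with the local geometry. Only its first moment is available, and for the gradient in the plane this moment is critical. We remove a whole cluster of close particles and put it back at a deterministic cost. By \eqref{GNZ}, this separates the shape of the cluster from the flow acting on it. The idea of making clusters rigid is taken from \cite{DG2}, and we cut off vector potentials as in \cite{D}. The Poisson limit then follows from the ergodic theorem and the Stein--Chen characterization \cite{Chen}.

Third, the blow-up factors cannot be computed. To show that they do not vanish, we open a large hole in the suspension and reduce the question to three particles in a linear flow.

The paper is organized as follows. Section \ref{sec2} lists the main estimates and deduces Theorem \ref{thm1} from them. Section \ref{sec3} contains local estimates and the lemmas on clusters. The main estimates are proved in Section \ref{sec4}, and Theorem \ref{thm2} in Section \ref{sec5}. Constants $C$ and $c$ may depend on $z$, $D$ and $\bvp$, but not on $L$ or on the gaps. The symbols $o_\PP$ and $O_\PP$ refer to convergence and boundedness in probability as $L\to\infty$.

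\section{Main Ingredients of the Proof}\label{sec2}

\subsection{Decomposition into Necks and Clusters}
A \emph{configuration} is a set $Y\subset\R^d$ whose points are at mutual distances larger than $2$. Its particles are the balls $B_1(y)$, $y\in Y$. A field in $H^1_{\rm loc}$ is \emph{$Y$-admissible} if it is divergence free and rigid on each particle. An admissible field $\bu$ is a \emph{$Y$-flow} in an open set if $\int e(\bu):e(\bz)=0$ for all admissible $\bz$ compactly supported in that set. This is the weak form of the first three lines of \eqref{sto}. We write
\[
\cE(x):=1+\int_{B_6(x)}|\nabla\bu|^2.
\]

Fix $r_0=1/10$ and $h_0=r_0^2$. Consider two particles $D_\pm$ at distance $h\leq h_0$. Choose coordinates $x=(x',x_d)$ in which their centers are $\pm(1+h/2)e_d$, and put
\[
\beta:=\sqrt{1-|x'|^2},\qquad \delta:=h+2(1-\beta),\qquad \delta_0:=h+|x'|^2.
\]
For $|x'|\leq5r_0$ we have $\delta_0\leq\delta\leq1.1\,\delta_0$. Let
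\[
\cN_r:=\{|x'|<r,\ |x_d|<\delta(x')/2\},
\]
with walls $\Gamma_r^\pm\subset\partial D_\pm$ and lateral boundary $\Sigma_r$. We call $\cN:=\cN_{r_0}$ a \emph{neck}. By the parallelogram law no third particle meets $B_{0.7}(0)$. Hence $\cN_{5r_0}$ lies in the fluid, and different necks are disjoint. The peak values in the neck are
\[
Z_1:=\|\nabla\bu\|_{L^\infty(\cN)},\qquad Z_2:=\|p-p_{\cN}\|_{L^\infty(\cN)},
\]
where $p_\cN$ is the mean of $p$ on $\Sigma_{r_0}$.

Let $\rho=\rho(z)\leq h_0$ be the constant fixed in Lemma \ref{count} below. Join two particles if their gap is smaller than $\rho$, and call the connected components \emph{clusters}. For a cluster $\cC$ with $K$ particles and barycenter $x_\cC$, set $B_\cC:=B_{20K}(x_\cC)$. Let $h_1\leq h_2$ be the two smallest numbers in the list formed by all the gaps within $\cC$ and two copies of $\rho$. If $K\geq2$, the neck with gap $h_1$ is called \emph{principal}; ties have probability zero. Define the weight
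\[
\omega:=\sum_\cC K^6\,\mathbf 1_{B_\cC}.
\]
If $\cC'\subset\cC$, then $B_{\cC'}\subset B_\cC$, so $\omega$ decreases when particles are removed. We call $Y$ \emph{tame} if all its clusters are finite and
\begin{equation}\label{tame}
\int_{B_r}\omega^2=O(r^d),\qquad \sup_{B_r}\omega=O(r^{1/4}),\qquad\text{as }r\to\infty.
\end{equation}
Adding or removing finitely many particles preserves tameness.

\subsection{Construction of Auxiliary Functions and Main Estimates}\label{aux}
Let $\bu$ be a flow near a neck, and let $\cE=\cE(0)$. Subtract from $\bu$ a rigid motion $\bps_0$ so that the centers of $D_\pm$ move with velocities $\pm\frac V2e_d$ and, if $d=3$, the spins about the axis are $\pm\frac\tau2$. Clearly $|\nabla\bps_0|\leq C\cE^{1/2}$. On the walls, $\tilde\bu:=\bu-\bps_0$ then satisfies
\begin{equation}\label{wall}
\tilde\bu'=\beta b\pm\tfrac12(\beta s+\tau x'^\perp),\qquad \tilde u_d\mp\tfrac12\nabla\delta\cdot\tilde\bu'=\pm\tfrac12V.
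\end{equation}
The vectors $s,b\in\R^{d-1}$ are the \emph{sliding} and \emph{rolling} velocities. The term with $\tau$ is absent if $d=2$. By incompressibility, the flux $J_\bu(x'):=\int_{-\delta/2}^{\delta/2}\tilde\bu'\,\mathrm dx_d$ satisfies $\nabla'\cdot J_\bu=-V$. So does
\[
J:=\frac{2d\,\delta_0\,b-4(b\cdot x')x'}{2d-1}-\frac{Vx'}{d-1}+Q.
\]
If $d=2$ we choose the constant $Q$ so that $J=J_\bu$. If $d=3$ we set $Q=0$. With the Keller-type function $k=x_d/\delta$, define
\begin{equation}\label{defv}
\begin{aligned}
\bv'&:=\beta b+(\beta s+\tau x'^\perp)k+6\Big(\frac J\delta-\beta b\Big)\Big(\frac14-k^2\Big),\\
v_d&:=-\frac V2-\nabla'\cdot\int_{-\delta/2}^{x_d}\bv'(x',t)\,\mathrm dt,\\
P&:=-\frac{12}{2d-1}\frac{b\cdot x'}{\delta_0^2}-\frac{3V}{(d-1)\delta_0^2}-12Q\int_0^{x_1}\frac{\mathrm dt}{(h+t^2)^3}.
\end{aligned}
\end{equation}
Then $\bv$ is divergence free, has flux $J$, and satisfies \eqref{wall}. Moreover,
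\begin{equation}\label{gradP}
\nabla'P=-12\,\delta_0^{-3}(J-\delta_0b).
\end{equation}
We put $A:=|s|+|b|+h^{-1/2}|V|+h^{-1}|Q|$, so that $|\nabla'P|\leq CA\delta^{-2}$.

\begin{prop}\label{neck}
We have $A\leq C\cE^{1/2}h^{(3-d)/4}$. There is a universal $\gamma\in(0,1/4]$ such that, in $\cN$,
\begin{equation}\label{expansion}
\Big|\nabla\bu-\Big(\frac s{\delta_0}+x_d\nabla'P\Big)\otimes e_d\Big|+\delta|\nabla(p-P)|\leq C\cE^{1/2}\delta^{\gamma-\frac{d-1}2}.
\end{equation}
Consequently, $\osc_\cN(p-P)\leq C\cE^{1/2}h^{\gamma-d/2}$, and
\begin{equation}\label{crude}
|\nabla\bu|\leq C\cE^{1/2}\delta^{-\frac{d+1}4}\quad\text{in }\cN,\qquad \osc_\cN p\leq C\cE^{1/2}h^{-\frac{d+3}4}.
\end{equation}
In these estimates $\cE$ may be replaced by $\int_{B_3(0)}|\nabla\bu|^2$.
\end{prop}

The balance of forces and torques improves \eqref{crude} as follows.

\begin{prop}\label{balance}
Suppose that all the other gaps of $D_+$ and $D_-$ are at least $h'$, where $h\leq h'\leq h_0$. Then
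\[
Z_j\leq C\cE^{1/2}(h')^{-5/12}g_j(h),\qquad j=1,2.
\]
\end{prop}

It is essential below that $5/12<1/2$. Next we let the gap close. A unit vector $n$ is \emph{available} at $y\in Y$ if $\dist(y+2n,Y\setminus\{y\})>2$. For $\mathsf S,\mathsf R\in\R^{d-1}$ let
\[
\Xi_1:=\sup_{\eta\in\R^{d-1},\,|k|\leq\frac12}\frac1{1+|\eta|^2}\Big|\mathsf S-k\Big(\mathsf R-\frac{4(\mathsf R\cdot\eta)\eta}{1+|\eta|^2}\Big)\Big|,\qquad
\Xi_2:=\frac{3\sqrt3}{16}|\mathsf R|.
\]
These are seminorms in $(\mathsf S,\mathsf R)$, and $\Xi_1\geq|\mathsf R|/2$.

\begin{prop}\label{touch}
Let $Y$ be tame, let $\bu$ be a $Y$-flow in $\R^d$, and let $n$ be available at $y\in Y$. There are \emph{blow-up factors} $\mathsf S,\mathsf R\in n^\perp$, linear in $\bu$ and zero for rigid $\bu$, with the following property. Let $h^{(i)}\to0$ and $R_i\to\infty$. Let $\bu_i$ be flows in $B_{R_i}$ for the configurations $Y\cup\{y+(2+h^{(i)})n\}$, such that
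\begin{equation}\label{finiteenergy}
\sup_{R>0}\ \limsup_{i\to\infty}\|\nabla(\bu_i-\bu)\|_{L^2(B_R)}<\infty.
\end{equation}
Then, in the neck with gap $h^{(i)}$, oriented by $e_d=n$,
\[
\frac{s_i}{\kappa(h^{(i)})}\to\mathsf S,\qquad \frac{12}{2d-1}\frac{b_i}{\kappa(h^{(i)})}\to\mathsf R,\qquad \frac{Z_j}{g_j(h^{(i)})}\to\Xi_j,\quad j=1,2.
\]
\end{prop}

The last two ingredients concern the random problem. The first is a strong form of the homogenization theorem of \cite{DG2}, adapted to \eqref{sto}.

\begin{prop}\label{hom}
Almost surely, $X$ is tame and each $\bu_E$ is an $X$-flow in $\R^d$. Moreover,
\begin{equation}\label{corrector}
\lim_{L\to\infty}\E\int_D\big|\nabla\bu_L(L\xi)-(\nabla\bu_{\nabla\bar\bu(\xi)})(L\xi)\big|^2\mathrm d\xi=0.
\end{equation}
In particular, $|\nabla\bu_L(L\xi)|^2$ is uniformly integrable with respect to $\PP\otimes\mathrm d\xi$ as $L\to\infty$.
\end{prop}

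\begin{prop}\label{negligible}
Let $\Omega'$ be the closure of the set obtained by removing the principal necks of $X_L$ from $\Omega$.

{\rm(a)} We have $\sup_{\Omega'}|\nabla\bu_L|=o_\PP(g_1(\eps))$ and $\sup_{\Omega'}|p_L|=o_\PP(g_2(\eps))$.

{\rm(b)} For $t>0$ and $M\geq1$, let $N_j(t,M)$ be the number of principal necks with gap larger than $M\eps$ and with $Z_j>tg_j(\eps)$. Then $\limsup_{L\to\infty}\E N_j(t,M)$ is finite, and it tends to zero as $M\to\infty$.

{\rm(c)} For fixed $M$, the expected number of non-principal necks with gap at most $M\eps$ tends to zero.
\end{prop}

\subsection{The Completion of the Proof of Theorem \ref{thm1}}
Let $\PP^0$ be the Palm distribution of $X$, that is, its law seen from a typical particle placed at the origin. Let $\mathbb S_+:=\{n:|n|=1,\ n_1>0\}$. Write $\Xi_j(X,n;E)$ for the quantity in Proposition \ref{touch} with $Y=X$, $y=0$ and $\bu=\bu_E$. It depends only on the symmetric part of $E$, because $\bu_E$ is rigid for skew $E$. We define
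\begin{equation}\label{Phi}
\Phi_j(E):=2^{d-1}z\lambda\ \E^0\int_{\mathbb S_+}\mathbf 1_{\{n\text{ is available at }0\}}\ \Xi_j(X,n;E)^{m_j}\,\mathrm dn.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $j$, $t$ and $M\geq1$. Almost surely, each pair of centers with gap at most $M\eps$ can be written in a unique way as
\[
y,\quad x=y+(2+\eps\theta)n,\qquad n\in\mathbb S_+,\quad 0<\theta\leq M.
\]
Call the pair \emph{tight} if in addition $y\in LU$. By \eqref{GNZ} and the definition of $\PP^0$,
\begin{multline}\label{palm}
\E\sum_{\text{tight pairs}}F\big(y/L,n,\theta,(X\setminus\{x\})-y\big)\\
=z\lambda\,\E^0\int_U\int_{\mathbb S_+}\int_0^MF(\xi,n,\theta,X)\,(2+\eps\theta)^{d-1}\mathbf 1_{\{\dist((2+\eps\theta)n,X)>2\}}\,\mathrm d\theta\,\mathrm dn\,\mathrm d\xi.
\end{multline}
As $L\to\infty$, the density on the right converges boundedly and almost everywhere to that of $\mathrm d\theta\,\mathrm d\Lambda$, where
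\[
\mathrm d\Lambda:=2^{d-1}z\lambda\,\mathbf 1_U(\xi)\,\mathbf 1_{\{n\text{ is available at }0\}}\,\mathrm d\xi\,\mathrm dn\,\mathrm d\PP^0.
\]
Let $W$ be the number of tight pairs in $X_L$ with $Z_j>tg_j(\eps)$. For a measurable function $\vartheta(\xi,n,X)\in[0,M]$, let $W^\vartheta$ be the number of tight pairs in $X$ with
\[
\theta<\vartheta\big(y/L,n,(X\setminus\{x\})-y\big).
\]

{\bf Step 1.} Put $\vartheta_*:=\min\{M,\ t^{-m_j}\Xi_j(X,n;e(\bar\bu)(\xi))^{m_j}\}$. We claim that
\begin{equation}\label{WW}
\limsup_{L\to\infty}\E|W-W^\vartheta|\leq\int|\vartheta-\vartheta_*|\,\mathrm d\Lambda.
\end{equation}
Let $\bu_{L,\xi}$ solve \eqref{sto} for the configuration $X$, with the container and the boundary data translated by $-L\xi$. The balls $B_R(y)$, $y\in X$, have bounded overlap, and $\bar\bu$ is smooth in $D$. Hence \eqref{corrector} shows that $\nabla\bu_{L,\xi}\to\nabla\bu_{\nabla\bar\bu(\xi)}$ in $L^2_{\rm loc}(\R^d)$, in measure with respect to $\mathrm d\xi\,\mathrm d\PP^0$. From any sequence of values of $L$ we can extract a subsequence along which this holds almost everywhere.

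Fix such a point $(\xi,X)$, an available $n$ and $\theta>0$, and insert a particle at $(2+\eps\theta)n$. Its cluster has bounded size as $L\to\infty$. By \eqref{insert} below, the gradient of the flow changes by a bounded amount in $L^2(\R^d)$. Thus Proposition \ref{touch} applies and gives $Z_j/g_j(\eps)\to\theta^{-1/m_j}\Xi_j$. For almost every $\theta\in(0,M)$, the indicator of $\{Z_j>tg_j(\eps)\}$ therefore tends to that of $\{\theta<\vartheta_*\}$. Now \eqref{WW} follows from \eqref{palm} by dominated convergence.

{\bf Step 2.} Suppose that $\vartheta$ depends on $X$ only through $X\cap B_R$, and is constant in $\xi$ on the cubes of a grid. Such functions approximate $\vartheta_*$ in $L^1(\Lambda)$. For bounded $f$, \eqref{GNZ} gives
\[
\E\big[W^\vartheta f(W^\vartheta)\big]=z\eps\,\E\sum_{y\in X\cap LU}\int_{\mathbb S_+}\int_0^{\vartheta}f\big(W^\vartheta(X\cup\{x\})\big)(2+\eps\theta)^{d-1}\mathbf 1_{\{\dist(x,X)>2\}}\,\mathrm d\theta\,\mathrm dn,
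\]
where $\vartheta=\vartheta(y/L,n,X-y)$. Here $W^\vartheta(X\cup\{x\})=W^\vartheta(X)+1$, unless $X\cup\{x\}$ has a second gap of size at most $M\eps$ within distance $R+10$ of $y$. For $\Lambda$-almost every $(\xi,n,X)$ this does not happen when $L$ is large, so its contribution tends to zero. By the mean ergodic theorem,
\[
2^{d-1}z\eps\sum_{y\in X\cap LU}\int_{\mathbb S_+}\vartheta\,\mathbf 1_{\{n\text{ is available at }y\}}\,\mathrm dn\longrightarrow a:=\int\vartheta\,\mathrm d\Lambda\qquad\text{in }L^1(\PP).
\]
Thus $\E[W^\vartheta f(W^\vartheta)]-a\,\E f(W^\vartheta+1)\to0$. The choice $f=1$ gives $\E W^\vartheta\to a$, and hence tightness. The choice $f=\mathbf 1_{\{l\}}$ gives $l\,\PP(W^\vartheta=l)-a\,\PP(W^\vartheta=l-1)\to0$. So $W^\vartheta$ is asymptotically Poisson with mean $a$. Together with \eqref{WW}, this yields
\begin{equation}\label{poisson}
\E W\to\int\vartheta_*\,\mathrm d\Lambda,\qquad \PP(W=0)\to\exp\Big(-\int\vartheta_*\,\mathrm d\Lambda\Big).
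\end{equation}

{\bf Step 3.} As $M\to\infty$, the integral $\int\vartheta_*\,\mathrm d\Lambda$ increases to $t^{-m_j}\int_U\Phi_j(e(\bar\bu))$. The expected number of gaps at most $\eps$ is bounded, by \eqref{palm}. Hence Proposition \ref{negligible}(b),(c) bounds $\limsup_L\E W$ independently of $M$. Taking $\bvp=Ex$ near $\overline D$, so that $\bar\bu=Ex$, we see that $\Phi_j(E)<\infty$. Since $\Xi_j$ is a seminorm in $E$, the function $\Phi_j$ is homogeneous of degree $m_j$, and it is continuous by dominated convergence.

Since $|\partial U|=0$, the expected number of gaps at most $M\eps$ within distance $5$ of $\partial(LU)$ tends to zero. By Proposition \ref{negligible}(a), the event in (i) therefore differs from $\{W=0\}$ by an event of probability at most $\E N_1(t,M)+o(1)$. Letting $L\to\infty$ and then $M\to\infty$ in \eqref{poisson} proves (i).

By (i) with $U=D$, we have $\|\nabla\bu_L\|_{L^\infty(\Omega)}=o_\PP(g_2(\eps))$. Hence $\sup_{\Omega'}|\sigma|=o_\PP(g_2(\eps))$ and, uniformly over all necks,
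\[
\big|\|\sigma\|_{L^\infty(\cN)}-Z_2\big|\leq\sup_{\Omega'}|p_L|+2\|\nabla\bu_L\|_{L^\infty(\Omega)}=o_\PP(g_2(\eps)).
\]
We obtain (ii) by the same argument, applied with levels slightly above and slightly below $t$.
\end{proof}

\section{Preliminaries}\label{sec3}

\subsection{Local Estimates}
We use the standard interior and boundary estimates for the Stokes system, and Bogovskii's right inverse of the divergence; see \cite{G}. Around any fluid point outside the necks, a ball of universal radius meets at most one particle. Hence, for every $a\in\R^d$,
\begin{equation}\label{regular}
|\nabla\bu|+|\nabla p|\leq C\cE(a)^{1/2}\quad\text{at all fluid points of $B_3(a)$ outside the necks}.
\end{equation}
For $\bu_L$ this holds up to $\partial(LD)$.

Suppose that $-\Delta\bw+\nabla q=\bff$ and $\nabla\cdot\bw=0$ in $\cN_{5r_0}$, and that $\bw=0$ on the walls. For $x\in\cN_{3r_0}$ let $\cN(x):=\{y\in\cN_{5r_0}:|y'-x'|<\delta(x')\}$. Rescaling this set to unit size, as in \cite[Section 3]{LX}, gives
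\begin{equation}\label{schauder}
(|\nabla\bw|+\delta|\nabla q|)(x)\leq C\delta^{-d/2}\|\nabla\bw\|_{L^2(\cN(x))}+C\delta\sup_{\cN(x)}(|\bff|+\delta|\nabla\bff|).
\end{equation}
On each vertical segment we have $\int|\bw|^2\leq\delta^2\int|\partial_d\bw|^2$. Let $\eta=\eta(x')$ be a cut-off function and $\bar q$ any constant. Testing the equation with $\eta^2\bw$ gives the Caccioppoli-type inequality
\begin{equation}\label{cacc}
\int\eta^2|\nabla\bw|^2\leq C\int|\nabla\eta|^2\big(|\bw|^2+\delta^2|q-\bar q|^2\big)+C\int\eta^2\delta^2|\bff|^2.
\end{equation}
Both \eqref{schauder} and \eqref{cacc} also hold in a flat layer of constant thickness $\delta$.

\subsection{Global Energy Estimates}\label{global}
In this subsection particles are allowed to touch.

\begin{lemma}\label{rigid}
Let $\cC$ be a cluster of $K$ particles. There is a linear operator $\cR_\cC$ on divergence-free fields $\bv\in H^1(B_\cC)$ with the following properties. The field $\cR_\cC\bv$ is divergence free and is supported within distance $\rho/3$ of the particles of $\cC$. On these particles $e(\cR_\cC\bv)=e(\bv)$. Finally,
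\[
\|\nabla\cR_\cC\bv\|_{L^2(\R^d)}\leq CK^2\|e(\bv)\|_{L^2(B_\cC)}.
\]
\end{lemma}

\begin{proof}
Let $\bps$ be the $L^2(B_\cC)$-projection of $\bv$ onto the rigid motions. By Korn's inequality and scaling, we can write $\bv-\bps=\operatorname{curl}\Psi$ in $B_\cC$, where $\Psi$ is linear in $\bv$ and
\[
\|\nabla^l\Psi\|_{L^2(B_\cC)}\leq CK^{2-l}\|e(\bv)\|_{L^2(B_\cC)},\qquad l=0,1,2.
\]
Here $\Psi$ is a stream function if $d=2$, and a vector potential if $d=3$; see \cite{CM}. Take a cut-off function $\chi$ that equals $1$ on the particles of $\cC$, is supported within distance $\rho/3$ of them, and satisfies $|\nabla^l\chi|\leq C\rho^{-l}$. Set $\cR_\cC\bv:=\operatorname{curl}(\chi\Psi)$.
\end{proof}

We make these choices so that they commute with translations. The supports for different clusters are disjoint. Suppose now that $\bv$ is divergence free and that $\nabla\bv=\sum_l\eta_l\nabla\bu_l+G$, with finitely many admissible fields $\bu_l$ and Lipschitz functions $\eta_l$. Then
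\[
\hat\bv:=\bv-\sum_\cC\cR_\cC\Big(\bv-\sum_l\eta_l(x_\cC)\bu_l\Big)
\]
is admissible. If $S$ denotes the union of the balls $B_\cC$ whose term is nonzero, then
\begin{equation}\label{glue}
\int|\nabla(\hat\bv-\bv)|^2\leq C\int_S\omega\Big(|G|^2+\sum_l\|\nabla\eta_l\|_{L^\infty}^2|\nabla\bu_l|^2\Big).
\end{equation}

Let $H_Y$ be the Hilbert space of $Y$-admissible fields $\bph$ with $\nabla\bph\in L^2(\R^d)$, modulo constants. Its norm is $\|e(\bph)\|_{L^2}=2^{-1/2}\|\nabla\bph\|_{L^2}$.

\begin{lemma}\label{dense}
Let $Y$ be tame. Every $\bph\in H_Y$ is the limit in $H_Y$, as $r\to\infty$, of compactly supported admissible fields $\bph_r$ with $\nabla\bph_r=\nabla\bph$ in $B_{r/2}$.
\end{lemma}

\begin{proof}
Normalize $\bph$ to have mean zero on $S_r:=B_{4r}\setminus B_{r/2}$. Let $\eta$ be a standard cut-off function between $B_r$ and $B_{2r}$. Let $\bv$ be obtained from $\eta\bph$ by a Bogovskii correction in $B_{2r}\setminus B_r$. Then $\nabla\bv=\eta\nabla\bph+G$, and the Sobolev--Poincar\'e inequality gives $\|G\|_{L^4}\leq Cr^{-d/4}\|\nabla\bph\|_{L^2(S_r)}$. Set $\bph_r:=\hat\bv$. By \eqref{tame}, for large $r$ we have $S\subset S_r$, and the right-hand side of \eqref{glue} is $O(\int_{S_r}|\nabla\bph|^2)$. This quantity tends to zero, and so does $\|\nabla(\bv-\bph)\|_{L^2}$.
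\end{proof}

\begin{lemma}\label{modify}
Let $Y$ and $Y'$ be tame and differ by finitely many points. For every $Y$-flow $\bu$ in $\R^d$ there is a $Y'$-flow $\bu'$, unique up to a constant, with $\nabla(\bu'-\bu)\in L^2(\R^d)$. We call it the \emph{modification} of $\bu$.

Suppose that $Y\subset Y'$. Let $\cC$ run over the clusters of $Y'$ that meet $Y'\setminus Y$, let $S=\bigcup B_\cC$, and let $\omega$ be the weight of $Y'$. Then
\begin{align}
\|\nabla(\bu'-\bu)\|_{L^2(\R^d)}^2&\leq C\sum_\cC K^4\int_{B_\cC}|e(\bu)|^2,\label{insert}\\
\|\nabla(\bu'-\bu)\|_{L^2(\R^d)}^2&\leq C\Big(\sup_S\omega\Big)\int_S|e(\bu')|^2.\label{delete}
\end{align}
Estimate \eqref{insert} also holds for two solutions of \eqref{sto} with the same boundary data.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{dense}. For existence we pass through $Y\cap Y'$, so it suffices to treat $Y\subset Y'$ in both directions. Put $\cR:=\sum_\cC\cR_\cC$.

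Given $\bu$, the field $\bu-\cR\bu$ is $Y'$-admissible. Let $\bph$ be the orthogonal projection of $\cR\bu$ onto $H_{Y'}$. Then $\bu'=\bu-\cR\bu+\bph$ is a $Y'$-flow, and $\|e(\bu'-\bu)\|_{L^2}\leq\|e(\cR\bu)\|_{L^2}$. This gives \eqref{insert}. In a container we project onto the admissible fields in $H^1_0(LD)$ instead.

Given $\bu'$, every compactly supported $\bz\in H_Y$ satisfies
\[
\int e(\bu'):e(\bz)=\int e(\bu'):e(\cR\bz)\leq C\Big(\sup_S\omega\Big)^{1/2}\|e(\bu')\|_{L^2(S)}\|e(\bz)\|_{L^2}.
\]
Let $\bph\in H_Y$ represent this functional. Then $\bu=\bu'-\bph$ is a $Y$-flow, and \eqref{delete} holds.
\end{proof}

\subsection{A Decoupling Inequality}
Let $\mathfrak n$ be Lebesgue measure on $(0,\rho)$ plus a unit mass at $\rho$. Let $\mathfrak m$ be the restriction of $\mathfrak n\otimes\mathfrak n$ to $\{h_1\leq h_2\}$. For a cluster $\cC$ of $X_L$, and for $x\in\R^d$ and $K\geq1$, put
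\[
\cE_\cC:=1+\int_{B_\cC}|\nabla\bu_L|^2,\qquad \cE_K(x):=C_0K^4\Big(1+\int_{B_{25K}(x)}|\nabla\bu_L|^2\Big).
\]

\begin{lemma}\label{count}
If $\rho=\rho(z)$ is small and $C_0$ is large, then $X$ is almost surely tame. Moreover, for every $F(h_1,h_2,\cE)\geq0$ that is nondecreasing in $\cE$,
\begin{equation}\label{decouple}
\E\sum_{\cC\subset X_L}K\,F(h_1,h_2,\cE_\cC)\leq C\sum_{K\geq1}2^{-K}\int_{LD}\int\E F\big(h_1,h_2,\cE_K(x)\big)\,\mathrm d\mathfrak m\,\mathrm dx.
\end{equation}
\end{lemma}

\begin{proof}
Call a finite set of centers connected if it is connected by gaps smaller than $\rho$. Iterating \eqref{GNZ} gives, for $G\geq0$,
\begin{equation}\label{GNZK}
\E\sum_{\substack{\cC\subset X\text{ connected}\\ \#\cC=K}}G(\cC,X\setminus\cC)\leq\frac{z^K}{K!}\int_{\text{connected}}\E\,G(\{x_1,\dots,x_K\},X)\,\mathrm dx_1\cdots\mathrm dx_K.
\end{equation}
If $K\geq3$, a connected set has a spanning tree of gaps smaller than $\rho$ that contains its two smallest gaps. There are $K^{K-2}$ labeled trees, and at most $K^2$ choices of these two edges. Use as variables $x_1$ and the edge vectors $(2+h)n$, where $0<h<\rho$, and integrate out everything except $x_1,h_1,h_2$. Since $K^K\leq e^KK!$, the resulting density is at most $(Cz)^K\rho^{K-3}$. For small $\rho$ this is at most $C4^{-K}$. The cases $K=1,2$ correspond to the atom of $\mathfrak n$.

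In particular, the expected number of connected $K$-sets meeting a unit ball is at most $CK4^{-K}$. Thus all clusters are finite, and $\sup_{B_1}\omega$ has moments of all orders. The ergodic theorem and the Borel--Cantelli lemma give \eqref{tame}.

Finally, let $\bu_L^-$ be the solution of \eqref{sto} with the cluster $\cC$ removed. By \eqref{insert},
\[
\cE_\cC\leq C_0K^4\Big(1+\int_{B_\cC}|\nabla\bu_L^-|^2\Big).
\]
The flow $\bu_L^-$ depends only on $X\setminus\cC$, and $B_\cC\subset B_{25K}(x_1)$. Hence \eqref{GNZK} gives \eqref{decouple}.
\end{proof}

\section{Proofs for the Main Estimates}\label{sec4}

\subsection{Estimates of $\nabla(\bu-\bv)$ and $\nabla(p-P)$}

\begin{proof}[Proof of Proposition \ref{neck}]
We normalize $\int_{B_3(0)}|\nabla\bu|^2=1$. Then $|s|+|b|+|\tau|\leq C$.

{\bf Step 1. The coefficients.} The argument is in the spirit of \cite{St}. On each vertical segment,
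\[
|\beta s+\tau x'^\perp|^2+\delta^{-2}|J_\bu-\delta\beta b|^2\leq C\delta\int|\partial_d\tilde\bu'|^2\,\mathrm dx_d.
\]
So the mean of the left-hand side over $\{|x'|<\sqrt h\}$ is at most $Ch^{(3-d)/2}$. If $d=3$, we test $\nabla'\cdot J_\bu=-V$ with a cut-off function of this disc and obtain $|V|\leq Ch^{1/2}$. If $d=2$, we obtain $|s|\leq Ch^{1/4}$, and on this interval
\[
J_\bu-\delta\beta b=(Q+hb/3)-Vx_1-bx_1^2+O(h^2).
\]
The equivalence of norms on quadratic polynomials then bounds $b$, $V$ and $Q$. In both cases
\[
A+|\tau|\leq Ca,\qquad\text{where }a:=h^{(3-d)/4}.
\]

{\bf Step 2. The residual.} We have $|(\nabla')^l\delta|\leq C_l\delta^{1-l/2}$, and the same bounds hold for $\beta-1$ and $\delta/\delta_0-1$. From \eqref{defv},
\[
|(\nabla')^l\partial_d^m\bv'|+\delta^{-1/2}|(\nabla')^l\partial_d^mv_d|\leq C_{l,m}\,a\,\delta^{-l/2-m}.
\]
Also $\partial_d^2\bv'=-12\delta^{-3}(J-\delta\beta b)=\nabla'P+O(a/\delta)$, by \eqref{gradP}. Hence $\bff:=\Delta\bv-\nabla P$ satisfies
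\begin{equation}\label{residual}
|\bff|+\delta|\nabla\bff|\leq Ca\delta^{-3/2},
\end{equation}
and $\nabla\bv=(s/\delta_0+x_d\nabla'P)\otimes e_d+O(a\delta^{-1/2})$. Note that $a\delta^{-1/2}\leq\delta^{(1-d)/4}$.

The pair $\bw:=\tilde\bu-\bv$, $q:=p-P$ solves the Stokes system with force $\bff$, and $\bw$ vanishes on the walls. Its energy in $\cN_{5r_0}\setminus\cN_{r_0/2}$ is bounded. By \eqref{schauder}, the estimate \eqref{expansion} follows once we prove
\begin{equation}\label{goal}
\int_{\cN(\bar x)}|\nabla\bw|^2\leq C\bar\delta^{\,1+2\gamma},\qquad \bar x\in\cN,\quad\bar\delta:=\delta(\bar x').
\end{equation}

{\bf Step 3. The case $d=2$.} The flux of $\bw$ is zero. Thus $\bw=\operatorname{curl}\Psi$ with $\Psi=0$ and $\nabla\Psi=0$ on both walls, and on each vertical segment
\[
\int(\delta^{-4}\Psi^2+\delta^{-2}|\bw|^2)\leq C\int|\nabla\bw|^2.
\]
Let $T(x_1):=\big(1+(\int_{\bar x_1}^{x_1}\delta^{-1})^2\big)^{1/2}$ and $\eta:=e^{-c_0T}$, where $0<c_0<1$. Then $\delta|\eta'|+\delta^2|\eta''|\leq Cc_0\eta$. Let $\chi(x_1)$ be a cut-off function between $|x_1|=2r_0$ and $|x_1|=3r_0$, and test the equation with $\operatorname{curl}(\chi\eta\Psi)$. For small $c_0$, the terms with derivatives of $\eta$ are absorbed, and
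\[
\int\chi\eta|\nabla\bw|^2\leq C\int_{\cN_{3r_0}}\eta\,\delta^2|\bff|^2+C\sup_{2r_0\leq|x_1|\leq3r_0}\eta.
\]
Since $|(\delta^{-1/2})'|\leq C/\delta$, we have $\delta\leq C\bar\delta T^2$. By \eqref{residual}, the first term on the right is therefore at most $Ca^2\int\eta\,\mathrm dx_1\leq Ca^2\bar\delta\leq C\bar\delta^{3/2}$. The second is at most $C\exp(-c\bar\delta^{-1/2})$. This proves \eqref{goal} with $\gamma=1/4$.

{\bf Step 4. The case $d=3$: decay toward the axis.} Let $I(r):=\int_{\cN_r}|\nabla\bw|^2$ and $\sqrt h\leq r\leq r_0$. The set $\cN_{2r}\setminus\cN_r$ is connected, its thickness is comparable to $r^2$, and its Poincar\'e constant is at most $Cr$. Let $\bar q$ be the mean of $q$ on this set. Squaring and integrating \eqref{schauder} gives
\[
r^{-2}\int_{\cN_{2r}\setminus\cN_r}\delta^2|q-\bar q|^2\leq C\int_{\cN_{2r}\setminus\cN_r}\delta^2|\nabla q|^2\leq C\big(I(3r)-I(r/2)\big)+Cr^2.
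\]
Thus \eqref{cacc} yields $I(r)\leq C(I(3r)-I(r/2))+Cr^2$. For $r=r_0$ this shows that $I(3r_0)\leq C$. Filling the hole gives $I(r/2)\leq\frac C{C+1}I(3r)+r^2$. By iteration, there is $\gamma_0\in(0,1]$ such that
\begin{equation}\label{decay}
I(r)\leq Cr^{\gamma_0},\qquad \sqrt h\leq r\leq3r_0.
\end{equation}

{\bf Step 5. The case $d=3$: from scale $\ell:=\bar\delta^{1/2}$ to scale $\bar\delta$.} We may assume that $\bar\delta$ is small. Let $\mathcal Q_r:=\{|y'-\bar x'|<r,\ |y_3|<\bar\delta/2\}$, where $C\bar\delta\leq r\leq c\ell$.

First let $(\bw_0,q_0)$ solve the homogeneous Stokes system in $\mathcal Q_r$, with $\bw_0=0$ on the flat walls. Horizontal derivatives of $(\bw_0,q_0)$ are solutions of the same kind. By \eqref{cacc} with $\bar q=0$, and by the integrated form of \eqref{schauder},
\[
r\|\nabla\nabla'\bw_0\|_{L^2(\mathcal Q_{r/4})}\leq C\big\||\nabla'\bw_0|+\bar\delta|\nabla'q_0|\big\|_{L^2(\mathcal Q_{r/2})}\leq C\|\nabla\bw_0\|_{L^2(\mathcal Q_r)}.
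\]
We apply this twice and use the embedding $H^2\subset L^\infty$ in the two horizontal variables. This gives
\begin{equation}\label{flat}
\int_{\mathcal Q_{\theta r}}|\nabla\bw_0|^2\leq C\theta^2\int_{\mathcal Q_r}|\nabla\bw_0|^2,\qquad0<\theta\leq1.
\end{equation}

Next we flatten the neck. Put $\alpha:=\delta/\bar\delta$, $x=(y',\alpha y_3)$, and
\[
\tilde\bw(y):=\big(\alpha\bw',\ w_3-y_3\nabla\alpha\cdot\bw'\big)(x).
\]
This transformation preserves divergence-free fields. In $\mathcal Q_r$ we have $|\alpha-1|\leq Cr/\ell$ and $|\nabla^l\alpha|\leq C\ell^{-l}$, so that
\[
|\nabla_y\tilde\bw-\nabla_x\bw|\leq C(r/\ell)\big(|\nabla\bw|+|\bw|/\bar\delta\big).
\]
Transform the test fields in the same way. By the vertical Poincar\'e inequality and \eqref{residual}, every divergence-free $\bz\in H^1_0(\mathcal Q_r)$ satisfies
\[
\Big|\int_{\mathcal Q_r}\nabla\tilde\bw:\nabla\bz\Big|\leq C\Big(\frac r\ell\|\nabla\tilde\bw\|_{L^2(\mathcal Q_r)}+r\Big)\|\nabla\bz\|_{L^2}.
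\]
Let $\bw_0$ be the homogeneous solution in $\mathcal Q_r$ with the boundary values of $\tilde\bw$, and take $\bz=\tilde\bw-\bw_0$. By \eqref{flat}, the function $\tilde I(r):=\int_{\mathcal Q_r}|\nabla\tilde\bw|^2$ satisfies
\[
\tilde I(\theta r)\leq C\big(\theta^2+(r/\ell)^2\big)\tilde I(r)+Cr^2.
\]
Fix $\theta$, and then $c$, so small that the factor in front of $\tilde I(r)$ is at most $\theta^{2-\gamma_0/2}$. By \eqref{decay}, $\tilde I(c\ell)\leq CI(2\ell)\leq C\ell^{\gamma_0}$. Iteration gives
\[
\tilde I(\bar\delta)\leq C(\bar\delta/\ell)^{2-\gamma_0/2}\ell^{\gamma_0}=C\bar\delta^{\,1+\gamma_0/4}.
\]
This is \eqref{goal} with $\gamma=\gamma_0/8$.

The remaining assertions follow from \eqref{expansion} and the bound on $A$, by integrating the pressure gradient along vertical and radial segments.
\end{proof}

\subsection{Estimates of $s$, $b$, $V$ and $Q$}

\begin{proof}[Proof of Proposition \ref{balance}]
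Each particle has a bounded number of necks. We apply \eqref{crude} in the other necks of $D_\pm$, and \eqref{regular} elsewhere. The set $\partial D_+\setminus\Gamma^+_{r_0}$ is connected. So, after adding a constant to $p$,
\begin{equation}\label{outside}
\int_{\partial D_\pm\setminus\Gamma_{r_0}^\pm}|\nabla\bu|\leq C\cE^{1/2}(h')^{-1/4},\qquad \sup_{\partial D_+\setminus\Gamma^+_{r_0}}|p|\leq\Pi:=C\cE^{1/2}(h')^{-\frac{d+3}4}.
\end{equation}

{\bf The flux.} Let $d=2$. Then $|P(r_0)-P(-r_0)|\geq c|Q|h^{-5/2}-C|b|$. By \eqref{outside} and the bound on $\osc_\cN(p-P)$,
\begin{equation}\label{estQ}
|Q|h^{-3/2}\leq C\cE^{1/2}\big(h(h')^{-5/4}+h^\gamma\big)\leq C\cE^{1/2}(h')^{-1/4}.
\end{equation}

{\bf The normal force.} Let $\hat p(x'):=p(x',\delta/2)$. The $e_d$-component of the force on $D_+$ vanishes. Hence \eqref{crude} and \eqref{outside} give
\[
\Big|\int_{|x'|<r_0}\hat p\,\mathrm dx'\Big|\leq C\Pi+C\cE^{1/2}h^{-1/4}.
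\]
After an integration by parts, the same bound holds for $\int x'\cdot\nabla'\hat p$. By \eqref{expansion}, replacing $\hat p$ with $P$ in this integral costs at most $C\cE^{1/2}h^{\gamma-1/2}$. The terms in $b$ and $Q$ are odd in $x'$, so
\[
\Big|\int_{|x'|<r_0}x'\cdot\nabla'P\Big|=\frac{12|V|}{d-1}\int_{|x'|<r_0}\frac{|x'|^2}{\delta_0^3}\geq c|V|h^{\frac{d-5}2}.
\]
We conclude that
\begin{equation}\label{estV}
|V|h^{-1/2}\leq C\cE^{1/2}\Big(h^{\frac{4-d}2}(h')^{-\frac{d+3}4}+h^{\gamma+\frac{3-d}2}\Big).
\end{equation}
We combine this with $|V|h^{-1/2}\leq C\cE^{1/2}h^{(3-d)/4}$. For $d=2$ and $d=3$, respectively, we use
\[
\min\{h^{1/4},h(h')^{-5/4}\}\leq h^{1/2}(h')^{-5/12},\qquad \min\{1,h^{1/2}(h')^{-3/2}\}\leq h^{1/8}(h')^{-3/8}.
\]
In both cases $|V|h^{-1/2}\leq C\cE^{1/2}\kappa(h)(h')^{-5/12}$.

{\bf The torques.} For $\eta\in\R^{d-1}$, let $\bps_\pm^\eta$ be the rotation about the center of $D_\pm$ which equals $(\beta\eta,\pm\eta\cdot x')$ on the wall. Define $T_\pm(r)\in\R^{d-1}$ by
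\begin{equation}\label{defT}
T_\pm(r)\cdot\eta:=\pm\int_{\partial D_\pm\setminus\Gamma^\pm_r}\bps^\eta_\pm\cdot2e(\bu)\nu.
\end{equation}
The pressure exerts no torque on a ball, so the integral over all of $\partial D_\pm$ is zero. On $\Gamma_r^\pm$ we have $\nu=\mp e_d+O(|x'|)$. Thus \eqref{expansion} and \eqref{crude} give
\[
T_\pm(r)=\int_{|x'|<r}\Big(\frac s{\delta_0}\pm\frac{\delta_0}2\nabla'P\Big)\mathrm dx'+O(\cE^{1/2}r^{2\gamma}).
\]
In both dimensions,
\[
\int_{|x'|<r}\frac{\mathrm dx'}{\delta_0}=\frac\pi{\kappa(h)}+O_r(1),\qquad \int_{|x'|<r}\frac{x_1^2\,\mathrm dx'}{\delta_0^2}=\frac\pi{2\kappa(h)}+O_r(1).
\]
The term in $V$ is odd. From \eqref{gradP} we obtain, for $0<r\leq r_0$,
\begin{equation}\label{torque}
\Big|T_\pm(r)-\frac\pi{\kappa(h)}\Big(s\pm\frac{6b}{2d-1}\Big)\Big|\leq C\cE^{1/2}r^{2\gamma}+C|Q|h^{-3/2}+C_r(|s|+|b|).
\end{equation}
Take $r=r_0$ and use \eqref{outside}, \eqref{estQ} and $|s|+|b|\leq C\cE^{1/2}$. This gives $|s|+|b|\leq C\cE^{1/2}\kappa(h)(h')^{-1/4}$. Altogether,
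\begin{equation}\label{estA}
A\leq C\cE^{1/2}\kappa(h)(h')^{-5/12}.
\end{equation}
By Proposition \ref{neck},
\[
Z_1\leq CAh^{-1}+C\cE^{1/2}h^{\gamma-\frac{d-1}2},\qquad Z_2\leq CAh^{-3/2}+C\cE^{1/2}h^{\gamma-\frac d2}.
\]
Since $h^{\gamma-(d-1)/2}=o(g_1(h))$ and $h^{\gamma-d/2}=o(g_2(h))$, the proposition follows.
\end{proof}

\subsection{Convergence of the Blow-up Factors}

\begin{proof}[Proof of Proposition \ref{touch}]
The local energies of the $\bu_i$ are bounded, and the other gaps of the two particles are bounded below. Normalize the additive constants and pass to a subsequence. Then $\bu_i\rightharpoonup\bu^*$ in $H^1_{\rm loc}$. Away from the contact point, $(\bu_i,p_i)\to(\bu^*,p^*)$ with all derivatives, locally uniformly up to the boundaries; here we use that the limiting fluid domain is connected. The field $\bu^*$ is admissible for $Y^*:=Y\cup\{y+2n\}$, and $\nabla(\bu^*-\bu)\in L^2(\R^d)$.

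By \eqref{estA}, $A\to0$. Hence the rigid motions of the two touching particles differ at most by a rotation about the axis, and they coincide if $d=2$. Also, \eqref{expansion} gives
\begin{equation}\label{limitbound}
|\nabla\bu^*|+\delta|\nabla p^*|\leq C\delta^{\gamma-\frac{d-1}2}\quad\text{in }\cN,
\end{equation}
where now $\delta$ is comparable to $|x'|^2$ and $C$ depends on the sequence. In particular, the integrals \eqref{defT} for $\bu^*$ converge absolutely at $r=0$. Call their values $T^*_\pm$, and set
\[
\mathsf S:=\frac{T^*_++T^*_-}{2\pi},\qquad\mathsf R:=\frac{T_+^*-T^*_-}\pi.
\]
By \eqref{estQ} and \eqref{estV}, $h^{-1/2}|V|+h^{-1}|Q|=o(\kappa(h))$ along the sequence. Letting $i\to\infty$ and then $r\to0$ in \eqref{torque} gives the limits of $s_i$ and $b_i$. The limits of $Z_j$ follow from Proposition \ref{neck} in the variable $\eta=x'/\sqrt h$. For $Z_2$ we use $\max_{t>0}t(1+t^2)^{-2}=3\sqrt3/16$.

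It remains to show that $\nabla\bu^*$ is determined by $\bu$. Let $\bph\in H_{Y^*}$ be the difference of two limits, possibly coming from different sequences. Let $\bz$ be a compactly supported $Y^*$-admissible field with $\nabla\bz=\nabla\bph$ near the two particles. We claim that
\begin{equation}\label{claim}
\int e(\bu^*):e(\bz)=0
\end{equation}
for each of the two limits $\bu^*$.

Integrate by parts in the fluid outside $\cN_r$. The other particles contribute nothing. The total force and torque on the body $D_+\cup D_-\cup\cN_r$ vanish for each $\bu_i$, and hence for $\bu^*$. So, in the integral over the boundary of this body, we may subtract a rigid motion from $\bz$. We may then assume that $\bz=0$ on $D_-$, and that on $D_+$ it is a rotation about the axis, which is zero if $d=2$.

The axial torque of $\bu_i$ on $D_+$ vanishes, and by \eqref{crude} its part on $\Gamma_r^+$ is $O(r)$. Hence $\partial D_+\setminus\Gamma_r^+$ contributes $O(r)$. The field $\bz$ is divergence free and tangent to the walls, which meet at the origin. So its flux through each component of $\Sigma_r$ is zero, and on each component we may subtract a constant from $p^*$. By \eqref{limitbound}, on $\Sigma_r$ we then have
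\[
|\sigma[\bu^*,p^*]|\leq C\delta^{\gamma-\frac d2},\qquad|\bz|\leq C\delta^{\gamma+\frac{3-d}2},\qquad|\Sigma_r|\leq C\delta^{\frac d2}.
\]
Thus $\Sigma_r$ contributes $O(r^{4\gamma})$. Letting $r\to0$ proves \eqref{claim}.

Subtract the two identities \eqref{claim} and use Lemma \ref{dense}. We get $e(\bph)=0$, so $\bph$ is constant. Therefore $\mathsf S$ and $\mathsf R$ depend only on $Y$, $\bu$, $y$ and $n$, and the whole sequence converges. Finally, the modifications given by Lemma \ref{modify} form a sequence that satisfies \eqref{finiteenergy}. They are linear in $\bu$, and they equal $\bu$ when $\bu$ is rigid.
\end{proof}

\subsection{Convergence of $\nabla\bu_L$}

\begin{proof}[Proof of Proposition \ref{hom}]
By Lemma \ref{count} and its proof, $X$ is tame and $\omega$ has all moments. The field $Ex-\sum_\cC\cR_\cC(Ex)$ is therefore a competitor in the definition of $\bu_E$. So $\nabla\bu_E$ exists, is unique, and is linear in $E$. By the ergodic theorem and Rellich's theorem, $\bph_E:=\bu_E-Ex$ can be normalized so that $L^{-1}\bph_E(L\cdot)\to0$ in $L^4_{\rm loc}$ almost surely.

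The solution $\bu_L$ minimizes the dissipation among $X_L$-admissible fields with its boundary data. Comparing with the field obtained from $L\bvp(\cdot/L)$ by Lemma \ref{rigid}, we find
\begin{equation}\label{apriori}
\mathcal D_L:=L^{-d}\int_{LD}|e(\bu_L)|^2\leq CL^{-d}\int_{L\operatorname{supp}\bvp}(1+\omega).
\end{equation}
Hence $\mathcal D_L$ is bounded in $L^2(\PP)$.

{\bf Upper bound.} Let ${\bf g}$ be smooth, divergence free, and equal to $\bvp$ outside a compact subset of $D$. Write $\nabla{\bf g}=\sum_la_lE_l$ in a basis of the trace-free matrices. Let $\eta\in C_c^\infty(D;[0,1])$ and $\eta_l:=(\eta a_l)(\cdot/L)$. Let $\bv$ be obtained from
\[
L{\bf g}(\cdot/L)+\sum_l\eta_l\bph_{E_l}
\]
by a Bogovskii correction in $LD$. Then $\nabla\bv=\sum_l\eta_l\nabla\bu_{E_l}+G$, where $G(L\cdot)\to(1-\eta)\nabla{\bf g}$ in $L^4(\R^d)$ almost surely. Apply \eqref{glue} to the clusters of $X_L$. By \eqref{tame}, the set $S$ lies within distance $o(L)$ of $LD$, and
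\[
\limsup_{L\to\infty}L^{-d}\int|\nabla(\hat\bv-\bv)|^2\leq C\|(1-\eta)\nabla{\bf g}\|_{L^4(D)}^2.
\]
The field $\hat\bv$ is a competitor for $\bu_L$. We use the ergodic theorem, let $\eta\uparrow1$, and then let ${\bf g}\to\bar\bu$ in $H^1(D)$. This bounds $\limsup\mathcal D_L$ almost surely. By \eqref{apriori} the bound passes to expectations:
\begin{equation}\label{limsup}
\limsup_{L\to\infty}\E\mathcal D_L\leq\int_De(\bar\bu):\mathbb Be(\bar\bu).
\end{equation}

{\bf Lower bound.} Let $G_L(\xi,X)$ be the value of $\nabla\bu_L$ at $L\xi$ for the configuration $X+L\xi$. By stationarity, \eqref{apriori} and Korn's inequality, $G_L$ is bounded in $L^2(\mathrm d\xi\,\mathrm d\PP)$. We use the compactness theorem for stochastic two-scale convergence in the mean \cite{BMW}, applied to the bounded sequence $L^{-1}\bu_L(L\cdot)$ in $L^2(\PP;H^1(D))$. For ergodic $X$ it states that, along a subsequence,
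\[
G_L\rightharpoonup G_\infty=\nabla{\bf U}(\xi)+\chi(\xi,X).
\]
Here ${\bf U}$ is the weak $H^1(D)$-limit of $L^{-1}\E\bu_L(L\cdot)$. For almost every $\xi$, $\chi(\xi,\cdot)$ is the value at the origin of a stationary gradient with mean zero.

The matrix $G_\infty$ is trace free, and its symmetric part vanishes when the origin lies in a particle. By the definition of $\mathbb B$,
\[
\liminf\E\mathcal D_L\geq\E\int_D|G_\infty^{\rm sym}|^2\geq\int_De({\bf U}):\mathbb Be({\bf U})\geq\int_De(\bar\bu):\mathbb Be(\bar\bu).
\]
By \eqref{limsup}, all these inequalities are equalities. So ${\bf U}=\bar\bu$ and $G_\infty=(\nabla\bu_{\nabla\bar\bu(\xi)})(0)$. For divergence-free fields, $\int(|\nabla\bu|^2-2|e(\bu)|^2)$ depends only on the boundary values. Likewise, $\E(|\nabla\bu_E|^2-2|e(\bu_E)|^2)=-\operatorname{tr}E^2$. It follows that $\|G_L\|_{L^2}\to\|G_\infty\|_{L^2}$, which proves \eqref{corrector}.

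Finally, take $\bvp=Ex$ near $\overline D$. By \eqref{corrector} and stationarity, there are a point $\xi_0\in D$ and a sequence $L_i\to\infty$ such that the solutions $\bu_{L_i,\xi_0}$ in the containers $L_i(D-\xi_0)$ satisfy
\begin{equation}\label{asconv}
\nabla\bu_{L_i,\xi_0}\to\nabla\bu_E\quad\text{in }L^2_{\rm loc}(\R^d),\quad\text{almost surely}.
\end{equation}
Therefore $\bu_E$ is an $X$-flow.
\end{proof}

\subsection{Estimates away from the Narrowest Necks}

\begin{proof}[Proof of Proposition \ref{negligible}]
Write $\langle F\rangle:=\eps\,\E\int_{LD}F\,\mathrm dx$. By \eqref{apriori}, $\langle\cE_K\rangle\leq CK^{4+d}$. By Proposition \ref{hom}, for each fixed $K$,
\begin{equation}\label{UI}
\lim_{M\to\infty}\limsup_{L\to\infty}\big\langle\cE_K\mathbf 1_{\{\cE_K>M\}}\big\rangle=0.
\end{equation}

{\bf Proof of (c).} A cluster has at most $CK$ necks. If one of them is non-principal and has gap at most $M\eps$, then $h_2\leq M\eps$. By \eqref{decouple}, the expected number of such necks is at most $CM^2\eps$.

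{\bf Proof of (b).} For $\eps\leq h\leq h_0$ we have $g_j(h)\leq C(\eps/h)^{1/2}g_j(\eps)$. Apply Proposition \ref{balance} with $h'=h_2$. A neck counted by $N_j(t,M)$ then satisfies $h_1<\rho$ and
\[
M\eps<h_1\leq C\eps\,t^{-2}\cE_\cC\,h_2^{-5/6}.
\]
We use \eqref{decouple} and integrate in $h_1$:
\[
\E N_j(t,M)\leq Ct^{-2}\sum_K2^{-K}\int h_2^{-5/6}\big\langle\cE_K\mathbf 1_{\{\cE_K>cMt^2h_2^{5/6}\}}\big\rangle\,\mathfrak n(\mathrm dh_2).
\]
Since $h_2^{-5/6}$ is integrable, (b) follows from \eqref{UI} by dominated convergence.

{\bf Proof of (a).} The functions $h_2^{-3/2}$ and $h_1^{-3/4}$ are $\mathfrak m$-integrable. Put $\Theta_\cC:=\cE_\cC h_2^{-3/2}$. From \eqref{decouple}, Markov's inequality and \eqref{UI}, we obtain
\begin{equation}\label{moments}
\E\sum_\cC K\big(\Theta_\cC+\cE_\cC h_1^{-3/4}\big)\leq CL^d,\qquad \max_\cC\Theta_\cC=o_\PP(L^d).
\end{equation}
Similarly, $\max_{a\in\mathbb Z^d}\cE(a)=o_\PP(L^d)$ and $\max_\cC h_1^{-1}=O_\PP(L^d)$.

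A non-principal neck that involves a particle of $\cC$ has gap at least $h_2$. By \eqref{crude}, in such a neck
\begin{equation}\label{nonprincipal}
|\nabla\bu_L|\leq C\Theta_\cC^{(d+1)/6},\qquad\osc p_L\leq C\Theta_\cC^{(d+3)/6}.
\end{equation}
Now $g_1(\eps)$ equals $L$ if $d=2$, and $L^3/(3\log L)$ if $d=3$. So \eqref{regular}, \eqref{moments} and \eqref{nonprincipal} give the assertion on the gradient.

For the pressure, note that $\Omega'$ is obtained from $\overline{LD}$ by removing obstacles with disjoint closures. Each obstacle is a ball, or two balls joined by a principal neck, and its boundary is connected. Hence any two points of $\Omega'\cap B_5(a)$ can be joined in $\Omega'$ by a curve of bounded length: take such a curve in $\overline{LD}$, and divert it along the boundaries of the obstacles. Along this curve we use \eqref{regular} outside the necks. For each non-principal neck we use \eqref{nonprincipal} between the first entry and the last exit. With $q_0:=6/(d+3)$, the oscillation $O(a)$ of $p_L$ on $\Omega'\cap B_5(a)$ thus satisfies
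\[
O(a)^{q_0}\leq C\sum_{a'\in\mathbb Z^d,\ |a'-a|\leq C}\cE(a')+C\sum_{\dist(\cC,a)\leq C}\Theta_\cC.
\]
By \eqref{moments}, $\E\sum_aO(a)^{q_0}\leq CL^d$, where $a$ runs over the lattice points within distance $1$ of $LD$. Any two points of $\Omega'$ are linked by a chain of at most $CL$ distinct overlapping sets $\Omega'\cap B_5(a)$. H\"older's inequality gives
\[
\osc_{\Omega'}p_L=O_\PP\big(L^{1+(d-1)/q_0}\big)=\begin{cases}O_\PP(L^{11/6}),&d=2,\\O_\PP(L^3),&d=3.\end{cases}
\]
Since $\int_\Omega p_L=0$ and $|\Omega|\geq cL^d$, we have
\[
\sup_{\Omega'}|p_L|\leq\osc_{\Omega'}p_L+CL^{-d}\sum_\cC\cE_\cC^{1/2}h_1^{-(d+3)/4}.
\]
By \eqref{moments} and the bound on $\max h_1^{-1}$, the last term is $O_\PP(L^{d^2/4})$. Since $g_2(\eps)$ equals $L^2$ if $d=2$, and $L^{9/2}/(3\log L)$ if $d=3$, the proof is complete.
\end{proof}

\section{The Proof of Theorem \ref{thm2}: Lower Bounds}\label{sec5}

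Since $\Xi_1\geq|\mathsf R|/2$, it suffices to show that the rolling factor $\mathsf R$ does not vanish almost surely.

\subsection{Three Particles in a Linear Flow}

\begin{lemma}\label{three}
Let $E'\in\mathbb M_0\setminus\{0\}$. For $Y=\{0,\xi\}$, let $\bu$ be the modification of the linear flow $E'x$. Then the set of $(\xi,n)\in\R^d\times\mathbb S_+$ such that $n$ is available at $0$ and $\mathsf R\neq0$ has positive measure.
\end{lemma}

\begin{proof}
We work in the coordinates of the neck, with $Y_h:=\{\pm(1+h/2)e_d\}$. The relative motion $(s,b,V,\tau)$ of the two particles is a linear function of the admissible field. Let $H^0_h\subset H_{Y_h}$ be the subspace on which it vanishes.

{\bf Step 1. A dual field.} Let $(\bv,P)$ be given by \eqref{defv}, with $b=e_1$ and with $s,V,Q,\tau$ equal to zero. Extend $\bv$ from $\cN$ to the two particles by the corresponding rotations. Then extend it to a divergence-free field $\bv_h$, supported in $\overline{B_5}$, whose energy outside $\cN$ is bounded. This is possible because the rest of $B_5$ is a connected, uniformly Lipschitz domain, and the boundary data have zero total flux. We have $\|e(\bv_h)\|^2_{L^2}\leq C/\kappa(h)$. Moreover,
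\[
\Big|\int e(\bv_h):e(\bz)\Big|\leq C\|\nabla\bz\|_{L^2},\qquad\bz\in H_h^0.
\]
Indeed, after subtracting a rigid motion, $\bz$ vanishes on both particles. Integrating by parts in $\cN$, we obtain a bounded term on $\Sigma_{r_0}$ and the integral of $\bff\cdot\bz$. As in \eqref{residual}, $|\bff|\leq C\delta^{-3/2}$. So the last integral is at most $\|\delta\bff\|_{L^2(\cN)}\|\nabla\bz\|_{L^2(\cN)}\leq C\|\nabla\bz\|_{L^2(\cN)}$.

Let $\bw_h$ be $\bv_h$ minus its projection onto $H^0_h$. Then $\|\nabla(\bw_h-\bv_h)\|_{L^2}\leq C$ and $\|e(\bw_h)\|_{L^2}^2\leq C/\kappa(h)$. The functional $\bz\mapsto\int e(\bw_h):e(\bz)$ on $H_{Y_h}$ depends only on $(s,b,V,\tau)$. The field $\bw_h$ has the least norm among the fields with its relative motion. So, under the coordinate reflections, it has the same parities as $b_1$: it is odd for $x_1\mapsto-x_1$ and even for the others. No other component of $(s,b,V,\tau)$ has these parities. Therefore
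\begin{equation}\label{dual}
\int e(\bw_h):e(\bz)=b_1[\bz]\,\|e(\bw_h)\|_{L^2}^2,\qquad\bz\in H_{Y_h}.
\end{equation}

Along a sequence $h\to0$, and up to constants, $\bw_h\rightharpoonup\bw$ in $H^1_{\rm loc}(\R^d\setminus\{0\})$. The limit solves the Stokes system in the exterior of two touching balls, which is connected. On the two balls it equals two different rigid motions. Thus $e(\bw)$ is not identically zero in the fluid. By analyticity, it is not identically zero outside $B_5$. There it is biharmonic and square integrable, so it has a convergent expansion in homogeneous terms of negative degrees. Let $H$, of degree $-l$, be the first nonzero term. For every unit vector $\theta$,
\begin{equation}\label{multipole}
r^le(\bw)(r\theta+\cdot)\to H(\theta)\in\mathbb M_0\quad\text{locally uniformly, as }r\to\infty.
\end{equation}

{\bf Step 2. Reciprocity.} Let $E\in\mathbb M_0$, and let $|\xi|$ be large. Let $\bu_h^0$ and $\bu_h$ be the modifications of $Ex$ for $Y_h$ and for $Y_h\cup\{\xi\}$. By uniqueness, $\bu^0_h$ is odd up to a constant. So its two particles have the same spin, and $b[\bu_h^0]=0$. Write $\cR_\xi$ for the operator of Lemma \ref{rigid} for the cluster $\{\xi\}$. For compactly supported $\bz\in H_{Y_h}$,
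\[
\int e(\bu_h-\bu_h^0):e(\bz)=\int e(\bu_h):e(\cR_\xi\bz).
\]
By Lemma \ref{dense} we may take $\bz=\bw_h$. Then \eqref{dual} gives
\[
\frac{|b_1[\bu_h]|}{\kappa(h)}\geq c\,\Big|\int e(\bu_h):e(\cR_\xi\bw_h)\Big|.
\]
Let $h\to0$. Near $\xi$ the fields $\bw_h$ converge smoothly. By Proposition \ref{touch},
\begin{equation}\label{Rlower}
|\mathsf R|\geq c\,\Big|\int e(\bu^*):e(\cR_\xi\bw)\Big|,
\end{equation}
where $\bu^*$ is the weak limit of $\bu_h$. By \eqref{insert}, $\|\nabla\bu^*-E\|_{L^2(\R^d)}\leq C|E|$, uniformly in $\xi$.

{\bf Step 3. A distant third particle.} Let $Ex+\bph^1_E$ be the modification of $Ex$ for a single particle at the origin. Take $\xi=r\theta$ and let $r\to\infty$. By uniqueness, $\nabla\bu^*(\xi+\cdot)-E\rightharpoonup\nabla\bph_E^1$ in $L^2$. By \eqref{multipole},
\[
r^l\int e(\bu^*):e(\cR_\xi\bw)\to\int e(\bph_E^1):e\big(\cR_0(H(\theta)x)\big)=-\int e(\bph_E^1):e(\bph^1_{H(\theta)}).
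\]
The last equality holds because $\bph^1_{H(\theta)}+\cR_0(H(\theta)x)$ belongs to $H_{\{0\}}$, to which $\bph^1_E$ is orthogonal. The last integral is an inner product of $E$ and $H(\theta)$ on $\mathbb M_0$.

The matrices $E=O^{\mathrm T}E'O$, with $O$ orthogonal, span $\mathbb M_0$. So the inner product is nonzero for a nonempty open set of pairs $(O,\theta)$, and this set is invariant under $O\mapsto-O$. For each such pair, \eqref{Rlower} gives $\mathsf R\neq0$ for all large $r$. Translating the configuration by $e_d$ and applying $O$, we obtain a set of positive measure in the variables $(O(\xi+e_d),Oe_d)\in\R^d\times\mathbb S_+$.
\end{proof}

\subsection{The Flow in a Large Hole}

\begin{lemma}\label{hole}
Let $Y$ be tame, and let $\bu$ be a $Y$-flow in $\R^d$ such that $r^{-d}\int_{B_r}|e(\bu)|^2$ has a finite positive limit. Let $\bu^R$ be the modification of $\bu$ for $Y\setminus B_R$. Then there are a sequence of integers $R\to\infty$, points $x_R$ with $R-|x_R|\to\infty$, numbers $a_R>0$, rigid motions $\bps_R$, and a matrix $E'\in\mathbb M_0\setminus\{0\}$ such that
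\[
a_R^{-1}\bu^R(x_R+\cdot)-\bps_R\to E'x\quad\text{in }C^1_{\rm loc}(\R^d).
\]
\end{lemma}

\begin{proof}
In this proof the constants depend on $Y$ and $\bu$. By the pigeonhole principle, there are arbitrarily large integers $R$ with
\[
\int_{B_{R+\sqrt R}\setminus B_{R-2\sqrt R}}|e(\bu)|^2\leq CR^{d-1/2}.
\]
Let $\tilde\bu$ be the modification of $\bu$ obtained by removing only the centers in the shell $B_R\setminus B_{R-\sqrt R}$. Set $m(r):=\max_{\overline{B_r}}|e(\bu^R)|$ for $r\leq R-2$. By \eqref{tame}, the weight is at most $CR^{1/4}$ in $B_{2R}$, and the relevant balls $B_\cC$ have radius $o(\sqrt R)$. Hence \eqref{delete} and \eqref{insert} give
\begin{gather*}
\|e(\bu^R-\bu)\|_{L^2}^2\leq CR^{d+1/4},\qquad\|e(\tilde\bu-\bu)\|^2_{L^2}\leq CR^{d-1/4},\\
\|e(\tilde\bu-\bu^R)\|_{L^2}^2\leq CR^{d+1/4}\,m(R-\sqrt R/2)^2.
\end{gather*}
The first bound and interior regularity give $m(R-2)\leq CR^2$. The other two, together with $\int_{B_{R/2}}|e(\bu)|^2\geq cR^d$, give $m(R-\sqrt R/2)\geq cR^{-1/8}$.

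Between these two radii, $m$ can therefore double only $O(\log R)$ times. So there is $r\in[R-\sqrt R/2,\ R-2-R^{1/4}]$ with $m(r+R^{1/4})\leq2m(r)$. Let $a_R:=m(r)$, and choose $x_R\in\overline{B_r}$ where this maximum is attained. The function $a_R^{-1}e(\bu^R)(x_R+\cdot)$ is biharmonic and bounded by $2$ in $B_{R^{1/4}}$, and it has norm one at the origin. By interior estimates, a subsequence converges with all derivatives to a constant $E'$ of norm one. The lemma follows after subtracting rigid motions.
\end{proof}

\subsection{The Completion of the Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\Phi_j(E)=0$ for some $j$ and some $E\neq0$. Let $\mathcal G$ be the set of tame configurations $Y$ with the following three properties:
\begin{itemize}
\item the convergence \eqref{asconv} holds;
\item the mean of $|e(\bu_E)|^2$ over $B_r$ tends to $E:\mathbb BE>0$;
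\item the factor $\mathsf R$ of $\bu_E$ vanishes for every $y\in Y$ and almost every available $n\in\mathbb S_+$.
\end{itemize}
By \eqref{Phi} and Proposition \ref{hom}, $\PP(X\in\mathcal G)=1$. Suppose that $Y\subset Y'$ both belong to $\mathcal G$ and differ by finitely many points. Applying \eqref{insert} in the containers and passing to the limit, we see that their flows $\bu_E$ are modifications of each other.

Iterating \eqref{GNZ} shows that $\PP(X\setminus B_R\notin\mathcal G)\leq e^{z|B_R|}\,\PP(X\notin\mathcal G)=0$. It also shows that almost every insertion of two non-overlapping particles into $X$, and hence into $X\setminus B_R$, leads to $\mathcal G$. We can therefore fix $X\in\mathcal G$ such that, for every integer $R$,
\[
X\setminus B_R\in\mathcal G,\qquad (X\setminus B_R)\cup\{y,\xi\}\in\mathcal G
\]
for almost all $y,\xi\in B_{R-2}$ with $|y-\xi|>2$.

Apply Lemma \ref{hole} to $X$ and $\bu_E$. Consider triples $(y,\xi,n)$ such that $|y-\xi|>2$ and $n\in\mathbb S_+$ is available at $y$ in $\{y,\xi\}$. For almost every such triple and all large $R$ in the sequence, the modification of $\bu^R$ for
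\[
Y_R:=(X\setminus B_R)\cup\{x_R+y,\ x_R+\xi\}
\]
has $\mathsf R=0$ at $(x_R+y,n)$. Fix such a triple. By Proposition \ref{touch}, we can choose $h_R\leq1/R$ so that the modification $\bu'_R$ of $\bu^R$ for $Y_R\cup\{x_R+y+(2+h_R)n\}$ satisfies
\begin{equation}\label{small}
|b[\bu_R']|\leq R^{-1}a_R\,\kappa(h_R).
\end{equation}

The three inserted particles are far from all the others. So \eqref{insert} and Lemma \ref{hole} give $\|\nabla(\bu'_R-\bu^R)\|_{L^2(\R^d)}\leq Ca_R$. Hence the fields $a_R^{-1}\bu_R'(x_R+\cdot)-\bps_R$ satisfy the hypotheses of Proposition \ref{touch}, with $Y=\{y,\xi\}$ and with $\bu$ the modification of $E'x$. By \eqref{small}, the factor $\mathsf R$ of this flow at $(y,n)$ is zero. This holds for almost every triple, which contradicts Lemma \ref{three} after a translation. Thus $\Phi_j(E)>0$.

If $\bvp$ does not coincide with a rigid motion on $\partial D$, then $e(\bar\bu)\not\equiv0$. Since $m_j\leq2$, it follows that $0<\int_D\Phi_j(e(\bar\bu))<\infty$. The last assertion now follows from Theorem \ref{thm1} with $U=D$, because $N\eps\to\lambda|D|$ in probability.
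\end{proof}

\end{document}
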